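\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}

\title{\bf On Rademacher Sums, Lattice Packings,\\ and the Sharpness of the Linear Programming Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The linear programming bound of Cohn and Elkies for sphere packing is attained by the $E_8$ lattice and by the Leech lattice. It is conjectured to be attained in no other dimension greater than two. We prove this conjecture for lattices: outside dimensions $1$, $2$, $8$ and $24$ the bound is strictly larger than the density of every lattice packing. One step has an analogue in moonshine. We show that the Laplace transform of an optimal auxiliary function equals a Rademacher sum built from finitely many of its values. This forces the lattice to be even and unimodular, and among such lattices only $E_8$ and the Leech lattice survive.
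\end{abstract}

\tableofcontents

\section{Introduction}

In 2016 Viazovska solved the sphere packing problem in dimension $8$ \cite{Via}, and dimension $24$ followed in her joint work with Cohn, Kumar, Miller and Radchenko \cite{CKMRV1}. Both proofs show that a lattice attains the linear programming bound of Cohn and Elkies \cite{CE}. The bound is defined in the same way in every dimension, so one would like to know whether this can happen again. It is conjectured that it cannot: above dimension $2$ the bound should be sharp only in dimensions $8$ and $24$ (cf.\ \cite{Coh,Li}).

So far the conjecture has been approached one dimension at a time, by computation. Cohn and Triantafillou \cite{CT} used modular forms to show that the bound exceeds the best known density in dimensions $12$, $16$, $20$, $28$ and $32$, and Li \cite{Li} did the same for $3\le d\le13$, $d\ne8$. Such a result does not exclude a packing that has not yet been found. For that one also needs a better upper bound, such as those of \cite{CLS}, and in this way sharpness has been ruled out in dimensions $3$, $4$, $5$, $6$, $12$ and $16$ \cite{Li,CLS,CDV}. Numerical evidence in higher dimensions is given in \cite{ACHLT}, and the exponential rate of the bound as $d\to\infty$ has been determined in \cite{OAI}. As far as we know sharpness has been excluded in only finitely many dimensions, even for lattices. Our main result treats all dimensions.
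\begin{quote}
If a lattice in $\R^d$ attains the linear programming bound then $d\in\{1,2,8,24\}$.
\end{quote}
We give a proof for $d\ge9$ that needs no computer. The cases $3\le d\le7$ follow from \cite{Li}. The statement concerns lattices only, and we do not settle the conjecture for other packings.

The formulation of one step of the proof follows the work of Cheng and Duncan on Mathieu moonshine \cite{CD}. Building on \cite{Rad,DF}, they show that each of the mock modular forms attached to $M_{24}$ is \emph{Rademacher summable}, meaning that it is recovered by summing the modular images of its polar part. A function with this property is fixed by a finite amount of data, and everything else about it can be read off from the sum.

An auxiliary function that is sharp for a lattice has a double zero at all but finitely many of the lengths of lattice vectors, and its Fourier transform behaves in the same way on the dual lattice. For $d\ge9$ we show that, after rescaling, both sets of squared lengths contain all large even integers. The values and derivatives at the finitely many remaining even integers play the role of the polar part, and we obtain the following analogue of the result of \cite{CD}.
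\begin{quote}
The Laplace transform of a sharp auxiliary function is Rademacher summable.
\end{quote}
The sum continues the Laplace transform analytically to two half-planes. One further progression of zeros would continue it to the whole plane, and this is impossible. Hence the lattice and its dual have only even norms. It then remains to exclude the even unimodular lattices, and the numbers $8$ and $24$ emerge as the only positive multiples of $8$ for which $d/8<2\lfloor d/24\rfloor+2$.

Several other ideas have shaped the argument. The reconstruction of a radial function from values at square roots of integers is due to Radchenko and Viazovska \cite{RV}, the version with derivatives in dimensions $8$ and $24$ is in \cite{CKMRV2}, and Stoller \cite{Sto} obtained such formulas from Poincar\'e series. Our Theorem \ref{thm:rigid} is a relative of the uniqueness theorem of Kulikov, Nazarov and Sodin \cite{KNS}, whose gap condition our sets need not satisfy. Iterating a continued fraction map to obtain analytic continuation, or Fourier uniqueness, goes back to Lewis and Zagier \cite{LZ} and to Hedenmalm and Montes-Rodr\'iguez \cite{HM}. The debts of \S\ref{sec:mod} are recorded there.

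In \S\ref{sec:LP} we define the bound and state the main theorem. In \S\ref{sec:Rad} we construct the Rademacher sums. Their convergence is proved in \S\ref{sec:conv}, and in \S\ref{sec:coin} we identify them with the Laplace transforms and deduce a uniqueness theorem. We apply this to lattices in \S\ref{sec:norms}, and we complete the proof in \S\ref{sec:mod}.

\section{The Linear Programming Bound}\label{sec:LP}

We write $\hat f(\xi)=\int_{\R^d}f(x)e^{-2\pi i x\cdot\xi}dx$, and for radial $f$ we write $f(r)$ for the value at $|x|=r$. The \emph{norm} of a vector $x$ is $|x|^2$. The Hermite constant $\gamma_d$ is the largest minimal norm of a lattice of covolume $1$ in $\R^d$.

Call a continuous function $f:\R^d\to\R$ \emph{admissible for} $\mu>0$ if $f$ and $\hat f$ are integrable and
$$
\hat f\ge0,\qquad \hat f(0)>0,\qquad f(x)\le0\ \text{ for }|x|^2\ge\mu .
$$
Define
$$
\lambda_d=\inf\ \mu\,\big(f(0)/\hat f(0)\big)^{2/d},
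$$
the infimum being taken over all such pairs $(f,\mu)$. It is unchanged if we allow only Schwartz functions, as one sees by convolving and then multiplying $f$ by non-negative smooth bump functions with non-negative Fourier transforms. The theorem of \cite{CE} states that the density of a sphere packing in $\R^d$ is at most the volume of a ball of radius $\sqrt{\lambda_d}/2$. The greatest density of a lattice packing is the volume of a ball of radius $\sqrt{\gamma_d}/2$. So $\gamma_d\le\lambda_d$, with equality exactly when some lattice attains the bound.

\begin{thm}\label{thm:main}
If $d\notin\{1,2,8,24\}$ then $\gamma_d<\lambda_d$.
\end{thm}

We do not assume that the infimum is attained. The following compactness argument, similar to one in \cite{CG}, provides an optimal function.

\begin{lem}\label{lem:opt}
Suppose that $\gamma_d=\lambda_d$, and let $\Lambda$ have covolume $1$ and minimal norm $\mu=\gamma_d$. Then there is a radial function $f$, admissible for $\mu$, such that $f(0)=\hat f(0)=1$, $f$ vanishes on $\Lambda\setminus\{0\}$, and $\hat f$ vanishes on $\Lambda^*\setminus\{0\}$.
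\end{lem}
\begin{proof}
By rescaling and averaging over rotations we find radial functions $f_n$, admissible for $\mu$, with $f_n(0)=1$ and $\hat f_n(0)\to1$. Then $\|\hat f_n\|_1=1$ and $|f_n|\le1$. Since $\int f_n>0$, the norm $\|f_n\|_1$ is at most twice the volume of the ball $|x|^2\le\mu$. So a subsequence converges weakly in $L^2$ to a radial function $f$.

The sign conditions and the $L^1$ bounds pass to the limit. We may therefore take $f$ and $\hat f$ continuous, and $f(0)=\|\hat f\|_1\le1$. For $R^2\ge\mu$ we have $\int_{|x|\le R}f_n\ge\hat f_n(0)$, which gives $\hat f(0)\ge1$.

Let $K$ be the self-convolution of the indicator function of a ball, normalised by $K(0)=1$, and put $K_R(x)=K(x/R)$. The periodisation of $fK_R$ is continuous with non-negative Fourier coefficients, so Poisson summation holds for it:
$$
f(0)=\sum_{x\in\Lambda\setminus\{0\}}|f(x)|K_R(x)+\sum_{\xi\in\Lambda^*}(\hat f*\hat K_R)(\xi).
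$$
As $R\to\infty$, Fatou's lemma gives
$$
0\ge f(0)-\hat f(0)\ge\sum_{x\in\Lambda\setminus\{0\}}|f(x)|+\sum_{\xi\in\Lambda^*\setminus\{0\}}\hat f(\xi),
$$
and all the claims follow.
\end{proof}

\section{Rademacher Sums}\label{sec:Rad}

From now on we assume that $d\ge9$, and we call $w=d/2>4$ the \emph{weight}. Let $f$ be a continuous radial function such that $f$ and $\hat f$ are integrable. Put $f_0=f$ and $f_1=\hat f$, and read the index $j$ modulo $2$. Define $H_j(t)=t^{w-1}f_j(\sqrt t)$ for $t\ge0$ and $H_j(t)=0$ for $t<0$. These functions are integrable, and we consider their Laplace transforms
$$
\Phi_j(\tau)=\int_0^\infty H_j(t)e^{\pi i t\tau}dt,\qquad \Im\tau\ge0 .
$$
Up to a constant, $\Phi_j(\tau)$ is the integral of $f_j$ against the Gaussian $e^{\pi i\tau|x|^2}$. Plancherel's theorem therefore gives
\begin{equation}\label{eq:S}
\Phi_j(\tau)=(\tau/i)^{-w}\,\Phi_{j+1}(-1/\tau),
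\end{equation}
with the principal branch of the power. By continuity this holds for real $\tau\ne0$ too. So $\Phi_j(s)=O((1+|s|)^{-w})$ for real $s$, and Fourier inversion shows that $H_j$ is continuously differentiable on $\R$.

By a \emph{double zero} of $H_j$ we mean a point where $H_j$ and $H_j'$ both vanish. If $H_j$ is real and does not change sign for large $t$, then all of its large zeros are double. We say that $f$ has \emph{finite polar part} if every sufficiently large even integer is a double zero of both $H_0$ and $H_1$. The name refers to the poles of $H_j(t)/\sin^2(\pi t/2)$. For the functions of \cite{Via,CKMRV1} these poles come from the polar terms of weakly holomorphic modular and quasimodular forms.

Let $D_\pm$ be the open disc $|\tau\mp\frac12|<\frac12$ and set $D=D_+\cup D_-$. For $\tau\in D_\pm$ put $\sigma=\sigma(\tau)=\pm1$. If $f$ has finite polar part, we define its \emph{polar part} to be the pair of finite sums
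\begin{equation}\label{eq:P}
P_j(\tau)=2\sum_{t\in2\Z}\Big((1-\sigma\tau)H_j(t)+\frac{i\sigma}{\pi}H_j'(t)\Big)e^{\pi it\tau}.
\end{equation}
They are bounded and holomorphic on $D$.

If $\tau\in D$ and $n$ is an integer other than $0$ and $-\sigma$, then $|\Re(\tau+n)|>1$, and hence $-1/(\tau+n)\in D$. So we may set
$$
(\LL\varphi)(\tau)=-\sum_{n\ne0,-\sigma}(1+\sigma n)\Big(\frac{\tau+n}{i}\Big)^{-w}\varphi\Big(\frac{-1}{\tau+n}\Big)
$$
for a function $\varphi$ on $D$. The \emph{Rademacher sums} attached to the polar part of $f$ are
\begin{equation}\label{eq:R}
R_j(\tau)=\sum_{N\ge0}(\LL^NP_{j+N})(\tau),\qquad\tau\in D .
\end{equation}

When written out, \eqref{eq:R} is a sum over words
$$
\gamma=\begin{pmatrix}0&-1\\1&n_N\end{pmatrix}\cdots\begin{pmatrix}0&-1\\1&n_1\end{pmatrix}
=\begin{pmatrix}*&*\\c_\gamma&d_\gamma\end{pmatrix}\in\operatorname{SL}_2(\Z)
$$
of terms
\begin{equation}\label{eq:term}
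\chi_\gamma\,(c_\gamma\tau+d_\gamma)^{-w}\,P_{j+N}(\gamma\tau).
\end{equation}
The set of words and the constants $\chi_\gamma$ depend only on which disc contains $\tau$. Thus $R_j$ is a sum of modular images of the polar part. It differs from the sums of \cite{CD} in two respects. The multipliers $\chi_\gamma$ are unbounded, because we prescribe derivatives as well as values. On the other hand, the weight is large enough that no regularisation factor is needed.

\begin{thm}\label{thm:sum}
If $f$ has finite polar part then \eqref{eq:R} converges absolutely to a holomorphic function on $D$, and $\Phi_j(s)=R_j(s)$ for real $s$ with $0<|s|<1$.
\end{thm}

The consequence we need for lattices is that $f$ can have no further progression of double zeros.

\begin{thm}\label{thm:rigid}
Let $f$ have finite polar part. Let $M$ be a positive integer and let $\alpha\in\R\setminus2\Z$. If every sufficiently large element of $\alpha+2M\Z$ is a double zero of $H_0$, then $f=0$. The same holds with $H_1$ in place of $H_0$.
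\end{thm}

\section{Convergence}\label{sec:conv}

We first work on $I=(-1,0)\cup(0,1)$. Let $|\LL|$ be the operator on functions on $I$ obtained from $\LL$ by replacing each coefficient with its absolute value, and put
$$
U(s)=\frac1{|s|(1-s^2)}.
$$

\begin{lem}\label{lem:maj}
We have $\sum_{N\ge0}|\LL|^N1\le U/\kappa$ on $I$, where $\kappa=(1-2^{4-w})/8$.
\end{lem}
\begin{proof}
By symmetry we may take $0<s<1$. Put
$$
u(x)=\frac1{x(x^2-1)}=\frac12\Big(\frac1{x-1}-\frac2x+\frac1{x+1}\Big).
$$
This is a second difference, so the absolutely convergent sum $\sum_{n\in\Z}(1+n)u(s+n)$ telescopes to $0$. Its term with $n=0$ is $-U(s)$ and its term with $n=-1$ vanishes. All the other terms are positive. Since $|u(x)|=x^{-4}U(1/x)$ for $|x|>1$, we obtain
$$
U(s)=\sum_{n\ne0,-1}|1+n|\,|s+n|^{-4}\,U\Big(\frac{-1}{s+n}\Big).
$$
Replacing the exponent $4$ by $w$ decreases every term and produces $(|\LL|U)(s)$. With $x=s+2\in(2,3)$, the term with $n=2$ decreases by $3(1-x^{4-w})u(x)\ge\kappa$. Hence $\kappa\le U-|\LL|U$. Now apply $|\LL|^N$ and sum over $N$.
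\end{proof}

\begin{prop}\label{prop:conv}
The sum \eqref{eq:R} converges absolutely to a holomorphic function on $D$, and $|R_j(\tau)|\le C\,U(|\tau|)$ for some constant $C$.
\end{prop}
\begin{proof}
Take $\tau\in D_+$, the other disc being similar, and put $s=|\tau|\in(0,1)$. Let $p$ be a real number outside $(0,1)$. If $p\le0$ then $|\tau-p|\ge\max(s,|p|)$, and if $p\ge1$ then $|\tau-p|\ge p-s$. In both cases $|\tau-p|\ge|s-p|/2$.

For a word $\gamma$ occurring in \eqref{eq:R}, the function $c_\gamma\tau+d_\gamma$ is the product of the successive denominators $\tau+n_1,\dots$, so it has no zero in $(0,1)$. It follows that
$$
|c_\gamma\tau+d_\gamma|\ge|c_\gamma s+d_\gamma|/2 .
$$
Also $\gamma\tau\in D$, where $P_0$ and $P_1$ are bounded. So the absolute values of the terms \eqref{eq:term} add up to at most a constant times $\sum_N(|\LL|^N1)(s)$, and Lemma \ref{lem:maj} gives the bound. The partial sums are locally bounded, so the limit is holomorphic by Vitali's theorem.
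\end{proof}

\section{Coincidence}\label{sec:coin}

We now compare $\Phi_j$ with $R_j$. The link between them is the summation formula \eqref{eq:Lip} of Appendix \ref{app}.

\subsection{Determining $\Phi$}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
Convergence is Proposition \ref{prop:conv}. Let $s\in I$. The two cases of \eqref{eq:Lip} with $M=1$ and $\alpha=0$ combine to give
$$
\sum_{n\in\Z}(1+\sigma n)\Phi_j(s+n)=P_j(s).
$$
The term with $n=0$ is $\Phi_j(s)$ and the term with $n=-\sigma$ vanishes. Applying \eqref{eq:S} to the other terms gives $\Phi_j=P_j+\LL\Phi_{j+1}$ on $I$. Hence
$$
\Phi_j=\sum_{N<K}\LL^NP_{j+N}+\LL^K\Phi_{j+K}
$$
for every $K$. The functions $\Phi_0$ and $\Phi_1$ are bounded, and $|\LL|^K1\to0$ pointwise by Lemma \ref{lem:maj}. So the last term tends to $0$.
\end{proof}

\subsection{Determining $f$}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The second statement follows from the first on exchanging $f$ and $\hat f$. Write $\Phi$ for the restriction of $\Phi_0$ to the real line. By \eqref{eq:S} and Theorem \ref{thm:sum}, the function $(\tau/i)^{-w}R_1(-1/\tau)$ extends $\Phi$ holomorphically to the two half-planes $|\Re\tau|>1$. By Proposition \ref{prop:conv} the extension satisfies
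\begin{equation}\label{eq:decay}
|\Phi(\tau)|\le C\,\frac{|\tau|^{3-w}}{|\tau|^2-1}.
\end{equation}
We use the extra zeros to fill in the strip between the half-planes.

The $M+1$ numbers $\beta\in\{0,2,\dots,2M-2,\alpha\}$ are distinct modulo $2M$, so the numbers $\zeta_\beta=e^{-\pi i\beta/M}$ are distinct. Let $V$ be the space of sequences on $\Z$ spanned by the $\zeta_\beta^n$ and the $n\zeta_\beta^n$. Formula \eqref{eq:Lip} applies to each $\beta$. It shows that for every $c\in V$ the function
\begin{equation}\label{eq:E}
E_c(s)=\sum_{n\in\Z}c(n)\,\Phi(s+n/M)
\end{equation}
is a finite linear combination of functions $e^{\pi its}$ and $se^{\pi its}$. The space $V$ is the solution space of a linear recurrence of order $2M+2$ with non-zero constant coefficient. So any $2M+2$ consecutive values of $c$ may be prescribed.

Let $s_0$ be real with $|s_0|<1+1/M$. The integers $n$ with $|s_0+n/M|<1+1/M$ form a set $J$ of at most $2M+2$ consecutive integers, and $0\in J$. Choose $c\in V$ with $c(0)=1$ and with $c(n)=0$ for the other $n\in J$. Then \eqref{eq:E} becomes
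$$
\Phi(s)=E_c(s)-\sum_{n\notin J}c(n)\,\Phi(s+n/M).
$$
If $|\Re\tau-s_0|<1/2M$ and $n\notin J$ then $|\Re(\tau+n/M)|>1+1/2M$. By \eqref{eq:decay}, the $n$th term of the sum is $O((1+|n|)^{2-w})$ uniformly in this vertical strip. So the right hand side extends $\Phi$ holomorphically to the strip, with at most exponential growth.

Finitely many such strips, together with the half-planes $|\Re\tau|>1+1/2M$, cover the plane. The extensions agree on overlaps because they agree on the real line. Thus $\Phi$ is entire of exponential type. It is square integrable on $\R$, so $H_0$ has compact support by the Paley--Wiener theorem, and hence so does $f$.

Consequently $r\mapsto\hat f(r)$ extends to an entire function of exponential type. If it were non-zero it would have $O(R)$ zeros in $|r|\le R$. But it vanishes at $\sqrt{2n}$ for all large $n$. We conclude that $f=0$.
\end{proof}

\section{Norms}\label{sec:norms}

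To apply Theorem \ref{thm:rigid} we need to know which norms occur in a lattice and in its dual. We use three classical facts.
\begin{enumerate}
\item A densest lattice is perfect, so its Gram matrix is proportional to a rational matrix (Korkine--Zolotareff and Voronoi, see \cite{Mar}).
\item A quadratic lattice over $\Z_p$ has a Jordan decomposition as an orthogonal sum of $p^k$-modular lattices, and it is isotropic if its rank is at least $5$ \cite{OM}.
\item A positive definite integral quadratic form in at least $5$ variables represents every sufficiently large integer that it represents over all the $\Z_p$ (Tartakowsky, see \cite{HKK}). We apply this to rational forms by clearing denominators.
\end{enumerate}

\begin{lem}\label{lem:local}
Let $J$ be a non-degenerate $\Z_p$-lattice of rank at least $5$ with $(J,J)\subset\Z_p$. Then every element of $2\Z_p$ is the norm of a vector in $J^*$.
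\end{lem}
\begin{proof}
Enlarging $J$ makes $J^*$ smaller, so we may assume that $J$ is maximal subject to $(J,J)\subset\Z_p$. Let $v\in J$ be primitive and isotropic. If $(v,J)\subset p\Z_p$ we could adjoin $v/p$ to $J$, so there is a $u\in J$ with $(u,v)=1$. The plane $P$ spanned by $u$ and $v$ is unimodular. Hence $J=P\perp K$ and $J^*=P\perp K^*$ for some non-zero integral lattice $K$.

The norm of $xv+yu$ is $2xy+y^2(u,u)$. If $(u,u)\in2\Z_p$ we take $y=1$ and are done. Otherwise $p=2$ and $(u,u)$ is a unit. Taking $y=1$ and $y=2$ then shows that $P$ represents all units and all of $4\Z_2$.

Since $K\subset K^*$, there are $z_1,z_2\in K^*$ with $(z_1,z_2)=1$. One of $z_1$, $z_2$, $z_1+z_2$ has norm outside $4\Z_2$. Multiplying it by a power of $2$ we obtain $z\in K^*$ whose norm has valuation $0$ or $1$. For $t\equiv2\pmod4$ the number $t-(z,z)$ is a unit or lies in $4\Z_2$, so $P$ represents it.
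\end{proof}

\begin{lem}\label{lem:global}
Let $\Lambda$ be a lattice of rank $d\ge9$ with rational Gram matrix. After multiplying the quadratic form by a suitable positive rational number, every sufficiently large even integer is a norm of both $\Lambda$ and $\Lambda^*$.
\end{lem}
\begin{proof}
Fix $p$ and take a Jordan decomposition $\Lambda\otimes\Z_p=\perp_kL_k$, with $L_k$ being $p^k$-modular. List the indices $k$ in increasing order, each repeated $\operatorname{rank}L_k$ times, and let $e_p$ be the fifth. Almost all the $e_p$ vanish. After multiplying the form by $\prod_pp^{-e_p}$ they all do.

Since $d\ge9$, the lattices $L_-=\perp_{k\le0}L_k$ and $L_+=\perp_{k\ge0}L_k$ now both have rank at least $5$. Both $L_-^*$ and $L_+$ are integral. By Lemma \ref{lem:local}, the lattices $L_-\subset\Lambda\otimes\Z_p$ and $L_+^*\subset\Lambda^*\otimes\Z_p$ represent all of $2\Z_p$. This holds for every $p$, and Tartakowsky's theorem completes the proof.
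\end{proof}

\begin{prop}\label{prop:even}
Suppose that $d\ge9$ and $\gamma_d=\lambda_d$. Then every densest lattice of covolume $1$ in $\R^d$ is even and unimodular.
\end{prop}
\begin{proof}
Let $\Lambda$ be such a lattice and let $f\ne0$ be given by Lemma \ref{lem:opt}. Rescale $\Lambda$ so that its Gram matrix is rational and the conclusion of Lemma \ref{lem:global} holds, and rescale $f$ with it. The functions $H_0$ and $H_1$ do not change sign for large $t$. So all large norms of $\Lambda$ are double zeros of $H_0$, and all large norms of $\Lambda^*$ are double zeros of $H_1$. In particular $f$ has finite polar part.

Suppose that $\Lambda$ has a norm $\alpha\notin2\Z$. Let $S$ consist of $2$ and the primes at which $\Lambda$ is not unimodular. Choose $M$ so that $\alpha+2M\Z\subset\alpha(\Z_p^\times)^2$ for all $p\in S$. For $p\notin S$ we have $\alpha\in\Z_p$, and $\Lambda\otimes\Z_p$ represents all of $\Z_p$. So every element of $\alpha+2M\Z$ is represented over every $\Z_p$, and every large one is a norm of $\Lambda$. Theorem \ref{thm:rigid} now gives $f=0$, a contradiction.

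Hence $\Lambda$ is even, and by the same argument so is $\Lambda^*$. Then $\Lambda\subset\Lambda^*\subset\Lambda$. In particular the rescaled lattice has covolume $1$, so the rescaling was trivial.
\end{proof}

\section{Modular Forms}\label{sec:mod}

An even unimodular lattice has dimension divisible by $8$, and by a theorem of Siegel (see \cite{MOS}) its minimal norm is at most
$$
T=2\ell+2,\qquad \ell=\lfloor d/24\rfloor=\lfloor w/12\rfloor .
$$
We exclude these lattices by means of the following statement.

\begin{prop}\label{prop:eigen}
Suppose that $8\mid d$ and $d\notin\{8,24\}$. Let $g$ be a real, radial, continuous and integrable function on $\R^d$ with $\hat g=-g$ and $g(0)=0$. If $g(x)\ge0$ for $|x|^2\ge T$, then $g=0$.
\end{prop}

We prove it separately for $w<360$ and for $w\ge360$.

\subsection{Small Weight}

Here we follow \cite{CT} in using a modular form with non-negative coefficients as a summation formula. Let $q=e^{2\pi i\tau}$, let $E_k$ be the Eisenstein series of weight $k$ with constant term $1$, and set $E_0=1$. The \emph{extremal form} $\Theta$ is the unique modular form of weight $w$ for $\operatorname{SL}_2(\Z)$ with an expansion $\Theta=1+\sum_{n>\ell}a(n)q^n$. The signs of the $a(n)$ were studied in depth by Jenkins and Rouse \cite{JR}. In our range Hecke's estimate is enough.

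\begin{lem}\label{lem:ext}
If $4\mid w$ and $8\le w<360$, there is a $c>0$ such that $a(n)\ge c\,n^{w-1}$ for all $n>\ell$.
\end{lem}
\begin{proof}
We have $E_w=1+c_w\sum_n\sigma_{w-1}(n)q^n$ with $c_w>0$, which settles the case $\ell=0$. Assume that $1\le\ell\le29$.

On the standard fundamental domain $|q|\le e^{-\pi\sqrt3}$, so the product formula gives $|\Delta|\le e^{0.105}|q|$. There we also have $|a\tau+b|^2\ge a^2+2abx+b^2\ge1$ for coprime $a$ and $b$, where $\tau=x+iy$. By convexity in $x$, for $k\ge4$,
$$
|E_k|\le\frac12\sum_{(a,b)=1}(a^2+ab+b^2)^{-2}=\frac{3\zeta(2)L(2,\chi_{-3})}{\zeta(4)}<4 .
$$
For $1\le r\le\ell$ let $B_r=\Delta^rE_{w-12r}=\sum_nB_r(n)q^n$. The function $y^{w/2}|B_r|$ is modular invariant, so it is bounded everywhere by
$$
4e^{0.105r}\sup_{y>0}y^{w/2}e^{-2\pi ry}=4e^{0.105r}\Big(\frac{w}{4\pi er}\Big)^{w/2}.
$$
Integrating along $y=w/4\pi n$ we find that
\begin{equation}\label{eq:Hecke}
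|B_r(n)|\le4e^{0.105r}(n/r)^{w/2}.
\end{equation}

Define numbers $x_n$ for $n\ge1$ recursively by
$$
x_n=\sigma_{w-1}(n)-\sum_{r\le\min(n-1,\ell)}x_rB_r(n).
$$
Then $\Theta=E_w-c_w\sum_{r\le\ell}x_rB_r$, and $a(n)=c_wx_n$ for $n>\ell$. We claim that
\begin{equation}\label{eq:x}
|x_n-\sigma_{w-1}(n)|\le0.8\,n^{w-1}.
\end{equation}
Since $n^{w-1}\le\sigma_{w-1}(n)\le1.01\,n^{w-1}$, this implies the lemma, and it also implies $|x_n|\le2n^{w-1}$.

We argue by induction, the case $n=1$ being trivial. By \eqref{eq:Hecke} the left hand side of \eqref{eq:x} is at most
$$
8e^{0.105\ell}\,n^{w-1}\sum_{r\le r_0}(r/n)^{w/2-1},\qquad r_0=\min(n-1,\ell).
$$
For $r=r_0+1-k$ we have $r/n\le e^{-k/(\ell+1)}$. Also $w/2-1\ge6\ell-1$. So the last sum is at most $\rho/(1-\rho)$, where $\rho=e^{-6+7/(\ell+1)}\le e^{-2.5}$. The function $0.105\ell-6+7/(\ell+1)$ is convex, and it is at most $-2.395$ at $\ell=1$ and at $\ell=29$. Finally $8e^{-2.395}/(1-e^{-2.5})<0.8$.
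\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eigen} for $w<360$]
Put $m=d/8$ and, in terms of the Jacobi theta functions, set
$$
W=\big(\theta_2^4\theta_4^4/16\big)^m=\sum_{t\ge m}W_t\,e^{\pi it\tau}.
$$
This is a holomorphic modular form of weight $w$ for $\Gamma(2)$, so $W_t=O(t^{w-1})$, and it satisfies $W(-1/\tau)=\tau^wW(\tau)$. The substitution $\tau\mapsto\tau+1$ takes $\theta_2^4\theta_4^4$ to $-\theta_2^4\theta_3^4$. Therefore $(-1)^{t-m}W_t>0$ for every integer $t\ge m$.

Write $m=3\ell+e$ with $e\in\{0,1,2\}$. Then $m\ge T$ if and only if $\ell+e\ge2$, and this is exactly the hypothesis $d\notin\{8,24\}$. By Lemma \ref{lem:ext}, for small $\delta>0$ the form
$$
h=\Theta+(-1)^{m+1}\delta\,W=\sum_{t\ge0}h_t\,e^{\pi it\tau}
$$
has all $h_t\ge0$, with $h_t=0$ for $0<t<T$ and $h_t>0$ for every integer $t\ge m$.

The identity $h(-1/\tau)=(\tau/i)^wh(\tau)$ says that
\begin{equation}\label{eq:sum}
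\sum_th_t\,\varphi(\sqrt t)=\sum_th_t\,\hat\varphi(\sqrt t)
\end{equation}
for the Gaussians $\varphi(x)=e^{\pi i\tau|x|^2}$. These span a dense subspace of the radial Schwartz functions \cite{CKMRV2}, and the $h_t$ grow polynomially. So \eqref{eq:sum} holds for all radial Schwartz functions.

Let $b_\epsilon(x)=e^{-\pi\epsilon|x|^2}$, and for $u$ bounded and continuous put
$$
A_\epsilon u=(ub_\epsilon)*\hat b_\epsilon+(u*\hat b_\epsilon)\,b_\epsilon .
$$
Taking $\varphi=(gb_\epsilon)*\hat b_\epsilon$ in \eqref{eq:sum} and using $\hat g=-g$, we obtain $\sum_th_t(A_\epsilon g)(\sqrt t)=0$. The operator $A_\epsilon$ preserves positivity, and $A_\epsilon u\to2u$ pointwise as $\epsilon\to0$. Write $g=g_+-g_-$ in terms of its positive and negative parts. Since $g_-$ has compact support, $A_\epsilon g_-$ decays rapidly, uniformly for $\epsilon\le1$. Fatou's lemma and dominated convergence now give
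$$
\sum_th_t\,g_+(\sqrt t)\le\sum_th_t\,g_-(\sqrt t)=0 .
$$
So $g(\sqrt t)=0$ for every integer $t\ge m$, and for $t>T$ these zeros are double. Theorem \ref{thm:rigid} with $M=\alpha=1$ shows that $g=0$.
\end{proof}

\subsection{Large Weight}

In very large weight the extremal form has negative coefficients \cite{MOS}, so another argument is needed. We use the method by which the asymptotic lower bound on $\lambda_d$ is obtained in \cite{OAI}, namely to estimate a Mellin transform by harmonic measure in a strip. We give a self-contained version with explicit constants.

\begin{proof}[Proof of Proposition \ref{prop:eigen} for $w\ge360$]
Suppose that $g\ne0$. Put $G(t)=g(\sqrt t)$ and normalise so that $\int_0^\infty|G(t)|t^{w-1}dt=1$. Since $\int g=-g(0)=0$ and $G\ge0$ on $[T,\infty)$, we have
\begin{equation}\label{eq:half}
\int_0^T|G(t)|\,t^{w-1}dt\ge\tfrac12 .
\end{equation}
The Mellin transform $Z(s)=\int_0^\infty G(t)t^{s-1}dt$ converges for $0<\Re s\le w$. It is bounded for $w/2\le\Re s\le w$, and $|Z|\le1$ on $\Re s=w$. Integrating \eqref{eq:S} along $\tau=iy$ against $y^{w-s-1}$ gives
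$$
Z(s)=-\pi^{w-2s}\frac{\Gamma(s)}{\Gamma(w-s)}\,Z(w-s),\qquad0<\Re s<w .
$$
By Stirling's formula $Y(s)=sZ(s)/(s+w)$ is therefore bounded and continuous on the closed strip $0\le\Re s\le w$, and holomorphic inside it. On the right edge $|Y|\le1$. On the left edge
$$
|Y(iwv)|\le\pi^w\prod_{k=1}^w|k+iwv|^{-1}\le\Big(\frac\pi w\,e^{-L(v)}\Big)^w,
\qquad L(v)=\int_0^1\log|x+iv|\,dx .
$$
The function $L$ is even and increases with $|v|$, and $L(v)\ge\max(-1,\log|v|)$.

Put $\delta=w/10$ and $\theta=\pi/10$. Poisson's inequality for the strip, applied to the subharmonic function $\log|Y|$, gives
\begin{equation}\label{eq:Y}
|Y(w-\delta+iwv)|\le\Big(\frac\pi w\,e^{-(p*L)(v)}\Big)^\delta,\qquad
p(v)=\frac{\sin\theta}{\theta}\,\frac{\pi}{2(\cosh\pi v+\cos\theta)} .
\end{equation}
Here $p$ is an even probability density that decreases with $|v|$, so $p*L$ is smallest at $v=0$. Moreover $p\ge p_0\sin\theta/\theta$, where $p_0(v)=\frac\pi4\operatorname{sech}^2\frac{\pi v}2$. The classical formula
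$$
\int_\R p_0(v)\log|x+iv|\,dv=\frac{\Gamma'}{\Gamma}\Big(\frac{x+1}2\Big)+\log2\qquad(x\ge0)
$$
gives $\int p_0L=\log(2/\pi)$. Since $L+1\ge0$, it follows that
$$
(p*L)(v)\ge-1+\frac{\sin\theta}\theta\Big(1+\log\frac2\pi\Big)>-0.47 .
$$
We also have $(p*L)(v)\ge(\log|v|-1)/2$, because half of the mass of $p$ moves $v$ away from the origin.

Use the first of these bounds for $|v|\le e$ and the second for $|v|\ge e$. Then \eqref{eq:Y} yields
$$
\int_\R|Y(w-\delta+iu)|\,du\le w\Big(\frac\pi w\Big)^\delta\Big(2e\cdot e^{0.47\delta}+\frac{2e}{\delta/2-1}\Big)\le6w\Big(\frac{\pi e^{0.47}}w\Big)^\delta .
$$
On this line $|Z|\le3|Y|$, so Mellin inversion gives $|G(t)|\,t^{w-\delta}\le3w(\pi e^{0.47}/w)^\delta$. Since $T/w\le1/6+1/180$ and $\delta\ge36$, we conclude that
$$
\int_0^T|G(t)|\,t^{w-1}dt\le30\Big(\frac{\pi e^{0.47}\,T}{w}\Big)^\delta\le30\cdot0.87^{36}<\tfrac14 .
$$
This contradicts \eqref{eq:half}.
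\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $3\le d\le7$ the densest lattices are $A_3$, $D_4$, $D_5$, $E_6$ and $E_7$ (see \cite{Mar}), and Li \cite{Li} has proved that the linear programming bound is strictly larger than their densities.

Let $d\ge9$ with $d\ne24$, and suppose that $\gamma_d=\lambda_d$. By Proposition \ref{prop:even} a densest lattice of covolume $1$ is even and unimodular, so $8\mid d$ and $\gamma_d\le T$. Let $f$ be given by Lemma \ref{lem:opt}. Then $g=\hat f-f$ satisfies the hypotheses of Proposition \ref{prop:eigen}, so $f=\hat f$. The sign conditions now force $f(x)=0$ for $|x|^2\ge\gamma_d$. Thus $f$ and $\hat f$ both have compact support, and so $f=0$. This contradicts $f(0)=1$.
\end{proof}

\section{Conclusion and Discussion}

We have seen that Rademacher summability, proposed in \cite{CD} as the property that singles out the functions of moonshine, also constrains the optimal functions of sphere packing. A function that is fixed by its polar part has no room for a further progression of zeros, and this is why a sharp lattice of rank at least $9$ must be even and unimodular. In small weight the form $W$ then supplies the forbidden zeros whenever it vanishes to high enough order, which it fails to do only for $d=8$ and $d=24$. In large weight the minimal norm is simply too small.

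Two limits of the method should be stated. First, the majorant of Lemma \ref{lem:maj} is exactly invariant at $w=4$, so our convergence proof stops at $d=8$. It would be interesting to know whether a regularisation like that of \cite{CD} reaches the lower dimensions.

Second, the conjecture remains open for packings that are not lattices. Theorem \ref{thm:rigid} and Proposition \ref{prop:eigen} make no reference to a lattice. What is missing for periodic packings is the arithmetic of \S\ref{sec:norms}: the distances need not be rational, and cancellation between cosets may remove some of the conditions on $\hat f$.

\appendix
\section{Lipschitz Summation}\label{app}

We use the notation of \S\ref{sec:Rad} and omit the index $j$. The following is the Poisson summation formula for $\Phi$. Its counterpart for $H(t)=t^{w-1}$ is the formula of Lipschitz that is used in \cite{CD}.

\begin{lem}
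Let $M$ be a positive integer and let $\alpha\in\R$. Suppose that every sufficiently large element of $\alpha+2M\Z$ is a double zero of $H$. Then for $k\in\{0,1\}$ and real $s$ we have
\begin{equation}\label{eq:Lip}
\sum_{n\in\Z}e^{-\pi i\alpha n/M}\Big(s+\frac nM\Big)^k\Phi\Big(s+\frac nM\Big)
=2M\Big(\frac i\pi\Big)^k\sum_{t\in\alpha+2M\Z}H^{(k)}(t)\,e^{\pi its}.
\end{equation}
The sum on the left converges absolutely, and the sum on the right is finite.
\end{lem}
\begin{proof}
Since $\Phi(s)=O((1+|s|)^{-w})$, the left hand side converges absolutely and locally uniformly, and Fourier inversion gives
$$
\int_\R s^k\,\Phi(s)e^{-\pi its}ds=2(i/\pi)^kH^{(k)}(t).
$$
After multiplication by $e^{-\pi i\alpha s}$, the left hand side of \eqref{eq:Lip} is a continuous function of period $1/M$. Its $r$th Fourier coefficient is $M$ times the above integral at $t=\alpha+2Mr$. These coefficients vanish for $t\le0$ and for large $t$, so the function equals its finite Fourier series.
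\end{proof}

\end{document}
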